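\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}

\title{Exponential complexity of hard ball systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The statistical theory of hyperbolic billiards rests on the hypothesis that the number of smooth branches of the $n$-th iterate meeting at one phase point is subexponential in $n$. We prove that this hypothesis is false for $N\ge3$ hard balls on a torus of any dimension $d\ge2$, for all masses and all small radii. For identical balls in dimension $d\ge3$, at any density below close packing, we show that the exponential growth rate of the number of collision histories is itself at least exponential in $N$.
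\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the singularities of the motion of $N$ hard balls of unit diameter and masses $m_1,\dots,m_N$ on the torus $\mathbb R^d/L\mathbb Z^d$, $d\ge2$. The balls fly freely until two centres $x_i,x_j$ are at distance one. Their velocities then become
\begin{equation}\label{eq:coll}
v_i'=v_i-\frac{\lambda}{m_i}\,\omega,\qquad v_j'=v_j+\frac{\lambda}{m_j}\,\omega,
\end{equation}
where $\omega=x_j-x_i$ and $\lambda=-2\mu_{ij}\,\omega\cdot(v_j-v_i)$. Here $\mu_{ij}=m_im_j/(m_i+m_j)$ is the reduced mass, and $\lambda$ is called the impulse. The total momentum is zero and the kinetic energy $E>0$ is fixed. Small radii on the unit torus correspond to large $L$.

This system is a semi-dispersing billiard, and its collision map is singular at tangential and multiple collisions. Let $\mathcal R_n$ be the open set of post-collisional states whose next $n$ collisions are of neither kind. The \emph{complexity} $K_n$ is the largest number of connected components of $\mathcal R_n$ whose closures have a point in common.

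Proofs of decay of correlations for billiards compare the expansion of the dynamics with the cutting caused by the singularities \cite{Young,CM,Szasz}. For this purpose one asks for \emph{subexponential complexity}:
\begin{equation}\label{eq:hyp}
\lim_{n\to\infty}\frac1n\log K_n=0 .
\end{equation}
For planar dispersing tables with smooth scatterers and finite horizon, $K_n$ grows at most linearly \cite{CM}. In higher dimension, B\'alint and T\'oth proved exponential mixing under a hypothesis of this kind \cite{BT08}. They later built a dispersing table for which $K_n$ grows exponentially \cite{BT12}. That table is regarded as exceptional, and the complexity hypothesis is a central conjecture of the subject, see \cite[Conjecture~4]{BGST}.

Hard balls are the main physical motivation for this theory. Their ergodicity is known \cite{Simanyi}, while their quantitative theory is wide open \cite{DL}. One would like to know whether \eqref{eq:hyp} holds for them, at least for typical masses and radii. To our knowledge this was undecided for $N\ge3$. We show that the answer is negative, with no genericity assumption: as soon as there is some room in the torus,
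\[
K_n\ge2^{(n-1)/4}\qquad\text{for all }n
\]
(Theorem~\ref{th:one}). The reason is that, for fixed scatterers, a tangency on a periodic orbit is a condition on the table. In a gas it can be produced by a ball at rest, whose position is a phase space variable.

A second question is how the combinatorics of the motion depends on $N$. Let $h$ be the exponential growth rate, in time, of the number of collision histories. Burago, Ferleger and Kononenko bounded such rates in order to prove that non-degenerate semi-dispersing billiards have finite topological entropy \cite{BFK1,BFK2}. On the other side, the Kolmogorov--Sinai entropy of a dilute gas is of order $N$ \cite{Chernov}, and we know of no larger lower bound for $h$. For identical balls and $d\ge3$ we prove
\[
h\ge\exp(cN)\,\sqrt E/L
\]
at every density below close packing (Theorem~\ref{th:two}). All the histories that we count occur arbitrarily close to one phase point. For very dilute systems the exponent $cN$ is optimal up to a factor $\log N$.

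The proof of the second result uses the frequency doubling mechanism of Burago and Ivanov \cite{BI}, by which $N$ balls in free space can collide exponentially many times (see \cite{Qiu} for the plane). In their examples the balls then disperse. We need two further ingredients: a way of driving the mechanism at constant strength for an arbitrarily long time, and a contact which turns a fixed fraction of the fast collisions into free binary choices.

In Section~\ref{sec:hist} we define histories and an auxiliary dynamics. In Section~\ref{sec:models} we solve the limiting problems which describe the motion near a tangent periodic orbit. The two theorems are stated and proved in Section~\ref{sec:main}, where we also explain what they do not say about entropy.

\section{Histories and pseudo-trajectories}\label{sec:hist}

\subsection{Collision histories}

We count every contact as a collision. A motion on a compact time interval is \emph{regular} if it has finitely many collisions, all with positive impulse, none at the endpoints, and no ball takes part in two of them at the same instant. Its \emph{history} consists of $N$ lists, the $i$-th of which gives the successive partners of ball $i$. As in the partially ordered trees of \cite{PST}, only the order along each particle is recorded. Exchanging two unrelated collisions thus does not produce a new history.

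Regularity and history are preserved by small changes of the initial state. Let $\mathcal N(T)$ be the number of histories of regular motions on $[0,T]$. Let $\mathcal N(T,z)$ be the number of those which occur for initial states arbitrarily close to the phase point $z$. We set
\[
h=\limsup_{T\to\infty}\frac{\log\mathcal N(T)}T,\qquad
h(z)=\liminf_{T\to\infty}\frac{\log\mathcal N(T,z)}T\le h .
\]

\begin{remark}\label{rem:norm}
Multiplying all velocities by a constant only changes the unit of time, so $h$ and $h(z)$ are proportional to $\sqrt E$. The motions constructed below converge to a reference motion with zero momentum. The prescribed momentum and energy are restored by a Galilean transformation and a change of the unit of time, both tending to the identity. These do not affect the succession of collisions, and we shall not mention them again.
\end{remark}

\subsection{Pseudo-trajectories}

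In a \emph{pseudo-trajectory} the balls move freely and may overlap, except at finitely many \emph{events}. An event is given by a pair of balls, a time and a real number $\lambda$. It acts by \eqref{eq:coll} with this value of $\lambda$ and with $\omega=x_j-x_i$, whatever the length of $\omega$. For a pair $\alpha=\{i,j\}$ of nearby balls, define the \emph{gap}
\[
g_\alpha=\tfrac12\big(|x_j-x_i|^2-1\big).
\]
Between events,
\begin{equation}\label{eq:free}
\ddot g_\alpha=|v_j-v_i|^2 .
\end{equation}
At an event of the pair $\alpha$, and at an event of a pair $\{i,k\}$ with $k\ne j$, the derivative $\dot g_\alpha$ jumps respectively by
\begin{equation}\label{eq:jumps}
\frac{\lambda}{\mu_{ij}}\,|x_j-x_i|^2\qquad\text{and}\qquad\frac{\lambda}{m_i}\,(x_j-x_i)\cdot(x_k-x_i).
\end{equation}
An event of $\alpha$ at time $t$ with $\lambda>0$ is an elastic collision exactly when
\begin{equation}\label{eq:true}
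g_\alpha(t)=0,\qquad \dot g_\alpha(t-)+\frac{\lambda}{2\mu_{ij}}=0 .
\end{equation}
We shall prescribe the events, solve \eqref{eq:true}, and then check that there are no other contacts. The following standard fact is enough to solve the equations.

\begin{lemma}\label{lem:brouwer}
Let $F_\eps$ be continuous maps from a neighbourhood of $\bar p\in\mathbb R^m$ to $\mathbb R^m$, converging uniformly to a $C^1$ map $F_0$ as $\eps\to0$. If $F_0(\bar p)=0$ and $DF_0(\bar p)$ is invertible, then for small $\eps$ there are zeros $p_\eps$ of $F_\eps$ with $p_\eps\to\bar p$.
\end{lemma}

\begin{proof}
Any sufficiently small closed ball centred at $\bar p$ is mapped into itself by $p\mapsto p-DF_0(\bar p)^{-1}F_\eps(p)$ once $\eps$ is small. Apply Brouwer's theorem.
\end{proof}

\section{Motion near a tangent periodic orbit}\label{sec:models}

\subsection{The reference orbit}\label{sec:ref}

Let $L>2$. Two balls $A$ and $B$ move on the closed geodesic $\mathbb Re_1$, which we call the \emph{axis}, with zero total momentum and relative speed $L-2$. They collide head-on once per unit time, say at the integer times, and each runs back and forth along a segment. We put the origin at the midpoint of the segment of $A$, and place a third ball $C$ at rest at $e_2$. Then $A$ touches $C$ tangentially at the times $j+\frac12$, $j\in\mathbb Z$, which we call \emph{passes}. There are no other contacts. This is the \emph{reference orbit}.

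Fix $t_0\in(0,\frac12)$ and an integer $J\ge1$, and consider the interval $I=[t_0,t_0+J+1]$. Take an initial state close to the reference one, and small real numbers $\lambda_0,\dots,\lambda_J$. We define a pseudo-trajectory on $I$ as follows. The balls $A$ and $B$ collide elastically. Near each pass, $\ddot g_{AC}$ is bounded away from zero by \eqref{eq:free}. Hence there is a unique time $t_j$ near $j+\frac12$ at which
\[
\dot g_{AC}(t_j-)=-\lambda_j/(2\mu_{AC}),
\]
and at this time we put an event of $\{A,C\}$ with impulse $\lambda_j$. By the implicit function theorem, the times of all these events and the states just before and after them are smooth functions of the initial state and of $\lambda_0,\dots,\lambda_J$.

\begin{remark}\label{rem:adm}
Suppose that for each $j$ either $\lambda_j>0$ and $g_{AC}(t_j)=0$ (a \emph{hit}), or $\lambda_j=0$ and $g_{AC}(t_j)>0$ (a \emph{miss}). Then $g_{AC}>0$ except at the hits, which are elastic collisions. Indeed, in a fixed neighbourhood of a pass, $g_{AC}$ is strictly convex on each side of $t_j$, and $\dot g_{AC}(t_j-)\le0\le\dot g_{AC}(t_j+)$. Outside these neighbourhoods the gap of the reference orbit is positive.
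\end{remark}

We linearize at the reference orbit. To first order the coordinate directions decouple, and the impulses $\lambda_j$ act only along $e_2$. Let $y_A,y_B,y_C$ be the displacements along $e_2$. Put
\[
M=m_A+m_B,\qquad Y=\frac{m_Ay_A+m_By_B}{M},\qquad s=y_C-Y,\qquad u=y_A-Y .
\]
A collision of $A$ and $B$ has impulse $2\mu_{AB}(L-2)$, and the $e_2$-component of its normal is $y_B-y_A$. Therefore
\begin{equation}\label{eq:lin}
\ddot s=a\sum_j\lambda_j\delta_{j+1/2},\qquad
\ddot u=\kappa\sum_ku(k)\,\delta_k-b_0\sum_j\lambda_j\delta_{j+1/2},
\end{equation}
where
\[
a=\frac1{m_C}+\frac1M,\qquad b_0=\frac{m_B}{Mm_A},\qquad\kappa=2(L-2).
\]
Write $s_j=s(j+\frac12)$ and $u_j=u(j+\frac12)$. The first order term of $g_{AC}(t_j)$ is
\[
\gamma_j=s_j-u_j .
\]
Let $\Delta u_j=u_{j+1}-2u_j+u_{j-1}$. From \eqref{eq:lin} we get
\[
\Delta u_j=-b_0\lambda_j+\tfrac\kappa2\big(u(j)+u(j+1)\big),\qquad u(j)+u(j+1)=2u_j-\tfrac12b_0\lambda_j .
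\]
With $b=b_0(1+\kappa/4)$, it follows that
\begin{equation}\label{eq:rec}
\Delta s_j=a\lambda_j,\qquad\Delta u_j=\kappa u_j-b\lambda_j .
\end{equation}
Conversely, every solution $(s_j,u_j)_{j\ge-1}$ of \eqref{eq:rec} for $j\ge0$ comes from a solution of \eqref{eq:lin} on $[-\frac12,\infty)$. Indeed, $s_0$ and $u_0$ are affine functions of the slopes at time $-\frac12$, with nonzero coefficients $1$ and $1+\kappa/4$.

\subsection{Hits and misses}

\begin{proposition}\label{prop:hits}
Let $\mathcal M$ be any set of positive odd integers. There is a solution of \eqref{eq:rec} such that $\lambda_j=0$, $\gamma_j>0$ for $j\in\mathcal M$, and $\lambda_j>0$, $\gamma_j=0$ for all other $j\ge0$.
\end{proposition}

\begin{proof}
Set $W_{-1}=W_0=1$. Given $W_j$, define
\[
(u_j,\gamma_j)=\Big(\frac{W_j}{a+b},\,0\Big)\ \text{ if }j\notin\mathcal M,\qquad
(u_j,\gamma_j)=\frac{W_j}{a+b+b\kappa/2}\Big(1,\frac\kappa2\Big)\ \text{ if }j\in\mathcal M .
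\]
For $j\ge0$, define $W_{j+1}$ by $\Delta W_j=a\kappa u_j$. By induction $W_j$ is nondecreasing and $u_j>0$. In both cases $W_j=(a+b)u_j+b\gamma_j$. Put
\[
s_j=u_j+\gamma_j,\qquad\lambda_j=\frac{\Delta\gamma_j+\kappa u_j}{a+b}.
\]
Since $(a+b)s_j=W_j+a\gamma_j$ and $(a+b)u_j=W_j-b\gamma_j$, both equations \eqref{eq:rec} hold. If $j\in\mathcal M$, then $\gamma_{j\pm1}=0$, so $\Delta\gamma_j=-\kappa u_j$ and $\lambda_j=0$. If $j\notin\mathcal M$, then $\Delta\gamma_j\ge0$ and $\lambda_j>0$.
\end{proof}

We shall also need a non-degeneracy property. Consider a solution of \eqref{eq:lin} on $I$ with hits $j_1<\dots<j_r$, where $j_{i+1}-j_i\le2$. Add a number $\sigma$ to the initial value of $y_C$, and let $\lambda_{j_1},\dots,\lambda_{j_{r-1}}$ vary, keeping the other data and impulses fixed. Then
\begin{equation}\label{eq:nondeg}
(\sigma,\lambda_{j_1},\dots,\lambda_{j_{r-1}})\longmapsto(\gamma_{j_1},\dots,\gamma_{j_r})\quad\text{is an invertible affine map.}
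\end{equation}
Indeed, $\gamma_j$ depends only on $\sigma$ and on earlier impulses, so the matrix is triangular. Its first diagonal entry is $1$. By \eqref{eq:rec}, each of the others equals $a+b$ or $2a+(2+\kappa)b$.

\subsection{A source of equal kicks}\label{sec:source}

In the rest of this section $d\ge3$ and all masses equal one. Define $\Lambda>1$ by $\Lambda+\Lambda^{-1}-2=a\kappa/(a+b)$. Then
\begin{equation}\label{eq:modes}
s_j=u_j=\Lambda^{\pm j},\qquad\lambda_j=\frac{\kappa\,\Lambda^{\pm j}}{a+b}
\end{equation}
are two solutions of \eqref{eq:rec} in which every pass is a hit. Neither has constant impulses, but their product is constant. The product can be realized mechanically, as an impulse times the inclination of its direction.

Place a fourth ball $C'$ at rest at $\frac L2e_1+e_3$. It touches $B$ at the times $j+\frac12$. We define events of $\{B,C'\}$, with impulses $\lambda_j'$ and times $t_j'$, as in Section~\ref{sec:ref}. To first order, the displacements of $(A,B,C)$ along $e_2$ and those of $(B,A,C')$ along $e_3$ obey two independent copies of \eqref{eq:lin}.

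For the first copy take the growing solution \eqref{eq:modes}. For the second take $c_0$ times the decaying one, where $c_0>0$. In each copy we fix the centre of mass by requiring that the three displacements sum to zero. This gives $Y=-s/3$, so the ball of the colliding pair which does not touch the resting ball has displacement $Y-u=-s/3-u$. Hence the displacement of $A$ along $e_3$ at the $j$-th pass is $\zeta_j=-\frac43c_0\Lambda^{-j}$. We choose $c_0$ so that
\begin{equation}\label{eq:const}
\lambda_j\zeta_j=-2\qquad\text{for all }j .
\end{equation}
Thus $C$ will receive equal kicks in the direction $e_3$.

\subsection{Frequency doubling}\label{sec:tree}

The kicks will be passed to a tree of touching balls. A \emph{comb} with $q$ teeth is a tree with vertices in $\mathbb Z^d$ consisting of a path
\[
P_0=e_2,\quad P_1=e_2+e_3,\quad P_2,\ \dots,\ P_r\qquad(r\ge2),
\]
and of $q$ further edges, the \emph{teeth}, attached to distinct vertices among $P_1,\dots,P_{r-2}$. The root $P_0$ is the ball $C$. We require the following.
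\begin{itemize}
\item The edges have length one, and edges with a common vertex are orthogonal.
\item On the torus, vertices not joined by an edge are at distance greater than one.
\item On the torus, all vertices but $P_0$ are at distance greater than one from the axis and from the centre of $C'$.
\end{itemize}

\begin{lemma}\label{lem:comb}
Let $0<\theta\le\frac14$ and let $L$ be large, depending only on $d$. If $2q+1\le\theta L(L/100)^{d-1}$, there is a comb with $q$ teeth and $5q+3$ vertices, whose second coordinates lie in $[1,\theta L+15]$.
\end{lemma}

\begin{proof}
List the basis vectors other than $e_3$ as $\nu_1=e_1,\dots,\nu_{d-1}=e_2$, and put $\xi=\sum_i\xi_i\nu_i$ with $\xi_i=(100/L)^i$. We define a nearest neighbour walk $(w_k)$ in the lattice orthogonal to $e_3$. It starts at $w_0=e_2$ with ten steps $e_2$. Afterwards, if some coordinate of $w_k$ is at least one unit below that of $11e_2+k\xi$, the walk takes a positive step in that coordinate. Otherwise it takes the four steps $e_1,-e_2,-e_1,e_2$. The walk never reverses its last step. For large $L$ and $k\ge10$, each coordinate of $w_k$ is within $3$ of that of $11e_2+k\xi$.

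The path consists of $P_0=w_0$ and of the two vertices $w_{k-1}+ke_3$, $w_k+ke_3$ at each height $k=1,\dots,2q+1$. At each even height $k\ge2$ we attach to $w_k+ke_3$ a tooth ending at $w_k+\nu+ke_3$. Here $\nu$ is a signed basis vector orthogonal to $e_3$ and to $w_k-w_{k-1}$, with the sign chosen so that $w_k+\nu\ne w_{k+1}$.

Edges with a common vertex are orthogonal. We have $w_{k+1}\ne w_{k-1}$, and $w_k+\nu$ differs from $w_{k-2},w_{k-1},w_k,w_{k+1}$. Hence distinct vertices not joined by an edge are at distance at least $\sqrt2$ in $\mathbb R^d$. The same holds on the torus if their heights differ by at most two.

Suppose that two vertices, whose heights differ by $D>2$, are within distance one on the torus. Then $D\ge L-1$. Let $i$ be the first index with $D\xi_i\le L/2$, which exists because $D\xi_{d-1}\le\theta L$. Then $D\xi_i\ge50$. The $\nu_i$-coordinate of a vertex of height $k$ is within $12$ of that of $11e_2+k\xi$. So the $\nu_i$-coordinates of the two vertices differ by an amount between $26$ and $L/2+24$, which is a contradiction.

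Finally, vertices of height at least $10$ have second coordinate in $[7,\theta L+15]$. Those of height $1,\dots,9$ have second and third coordinates in $[1,10]$ and first coordinate in $[-1,1]$. This gives the last requirement.
\end{proof}

Following \cite{BI}, we give each edge $\alpha$ of a comb a \emph{level} $k(\alpha)$. The edge $P_0P_1$ has level $5$. Suppose that the edge entering $P_i$ has level $k$. If $P_i$ has no tooth, the next edge of the path has level $k+1$. Otherwise the tooth has level $k+1$ and the next edge of the path has level $k+2$. The \emph{inputs} of an edge are the adjacent edges of lower level.

We also define sets of times $S_\alpha$ and $Z_\alpha$. For the first edge, $S_\alpha=\frac12+\mathbb Z$. For any other edge, $S_\alpha$ is the union of the sets $Z_{\alpha'}$ of its inputs. In all cases $Z_\alpha$ is the set of midpoints of consecutive points of $S_\alpha$. By induction these are arithmetic progressions, whose step is halved along the path after each tooth. Adjacent edges have disjoint sets $Z_\alpha$. For the last edge $\alpha_*=P_{r-1}P_r$ the step is
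\[
\tau=2^{-q},
\]
and all the sets lie in $\frac\tau2\mathbb Z$. For $\alpha\ne\alpha_*$ we put $f_\alpha(t)=\dist(t,Z_\alpha)$, so that
\begin{equation}\label{eq:saw}
\ddot f_\alpha=2\sum_{t\in Z_\alpha}\delta_t-2\sum_{t\in S_\alpha}\delta_t .
\end{equation}
These functions will be the rescaled gaps. Each one bounces with unit speed between the kicks of its inputs.

\subsection{The last contact}

The ball $P_r$ will slide slowly past $P_{r-1}$. By \eqref{eq:free} this gives the last gap a constant positive acceleration, which we choose so as to almost cancel the mean effect of the kicks. Once in each period the two balls then either collide or narrowly miss. Chaos near grazing impacts is well known \cite{Nordmark}, and the next proof is an anti-integrable limit argument in the sense of \cite{AA}.

\begin{proposition}\label{prop:probe}
Let $\eta=1/100$, and let $k_0<\dots<k_m$ be integers with $k_{i+1}-k_i\in\{1,2\}$. There are points $r_i$ with $|r_i-k_i|\le\eta$, and a continuous function $\phi\ge0$ on $[r_0,r_m]$ vanishing exactly at the $r_i$, such that in $(r_0,r_m)$
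\[
\ddot\phi=1-\eta-\sum_{k\in\mathbb Z}\delta_{k+1/2}+2\sum_{0<i<m}w_i\,\delta_{r_i},\qquad w_i=-\dot\phi(r_i-)>0 .
\]
\end{proposition}

\begin{proof}
Write $r_i=k_i+\xi_i$, with $|\xi_i|\le\eta$ and $\xi_0=\xi_m=0$. Put
\[
l_i=r_{i+1}-r_i\in[0.98,\,2.02],\qquad c_i=\frac{\xi_{i+1}^2-\xi_i^2}{2l_i},
\]
so that $|c_i|\le\eta^2$. On $[r_i,r_{i+1}]$ define
\[
\phi(t)=\tfrac12\dist(t,\mathbb Z)^2-\tfrac12\xi_i^2-c_i(t-r_i)+\tfrac\eta2(t-r_i)(r_{i+1}-t).
\]
This function vanishes at both endpoints and satisfies the equation between them. Moreover
\[
\dot\phi(r_i+)=\xi_i-c_i+\tfrac\eta2l_i,\qquad\dot\phi(r_i-)=\xi_i-c_{i-1}-\tfrac\eta2l_{i-1}.
\]
These slopes are opposite if and only if
\[
\xi_i=\tfrac12(c_{i-1}+c_i)+\tfrac\eta4(l_{i-1}-l_i),\qquad0<i<m .
\]
The right-hand side has modulus at most $\eta^2+0.26\,\eta<\eta$, so Brouwer's theorem gives a solution. For this solution
\[
w_i=\tfrac\eta4(l_{i-1}+l_i)+\tfrac12(c_{i-1}-c_i)\ge0.49\,\eta-\eta^2>0 .
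\]
Also $\dot\phi(r_0+)>0$ and $\dot\phi(r_m-)<0$. By convexity, $\phi>0$ on $(r_i,k_i+\frac12]$ and on $[k_{i+1}-\frac12,r_{i+1})$. If $k_{i+1}-k_i=2$, then on the remaining unit interval $\phi\ge\frac\eta2(0.49)^2-\frac12\eta^2>0$.
\end{proof}

Fix $t_*\in Z_{\alpha_*}$. A \emph{pattern} is a finite set of odd integers. Given a pattern, let $(k_i)$ enumerate the integers outside it in a sufficiently long range, and put
\begin{equation}\label{eq:last}
f_{\alpha_*}(t)=2\tau\,\phi\big((t-t_*)/\tau\big).
\end{equation}
This function has acceleration $2(1-\eta)/\tau$, its slope jumps by $-2$ on $S_{\alpha_*}$, and it is reflected elastically at its zeros. There is one zero within $\eta\tau$ of $t_*+k\tau$ for each $k$ outside the pattern, and there are no others.

\section{Complexity of hard ball systems}\label{sec:main}

\subsection{Main results}

For the first theorem we only need room for the balls which do not take part in the reference orbit.

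\begin{theorem}\label{th:one}
Let $d\ge2$, $N\ge3$, $L>2$, and let the masses be arbitrary. Suppose that $N-3$ points of the torus can be placed at mutual distances greater than $1$ and at distance greater than $2$ from the axis. Then
\[
K_n\ge2^{(n-1)/4}\qquad\text{for all }n\ge1 .
\]
\end{theorem}

The assumption is empty for $N=3$. For every $N$ it holds when the radii are small compared with the torus. For large $N$ it holds at every fixed density below close packing.

\begin{proof}
Keep $N-3$ balls at rest at the given points, and let the other three follow the reference orbit. Let $z_*$ be its post-collisional state at time $1$. Fix $n$, take $J=n+1$, and let $\mathcal M$ be a set of positive odd integers.

Take the solution given by Proposition~\ref{prop:hits}, and let the unknown $p=(\sigma,\lambda_{j_1},\dots,\lambda_{j_{r-1}})$ of \eqref{eq:nondeg} vary near its value $\bar p$ for this solution. Multiply the initial displacements, their velocities and the impulses by $\eps$, and form the pseudo-trajectory of Section~\ref{sec:ref}. By Taylor's formula,
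\[
\eps^{-1}g_{AC}(t_j)=\gamma_j(p)+O(\eps)
\]
uniformly in $p$. By \eqref{eq:nondeg} and Lemma~\ref{lem:brouwer}, there are $p_\eps\to\bar p$ for which $g_{AC}(t_j)=0$ at all the intended hits. For small $\eps$ the impulses at these hits are positive, and so are the gaps at the intended misses. By Remark~\ref{rem:adm} we obtain a regular motion, in which $A$ misses $C$ exactly at the passes in $\mathcal M\cap[0,J]$.

The state of this motion just after the first collision of $A$ and $B$ belongs to $\mathcal R_n$, and tends to $z_*$ as $\eps\to0$. Each subsequent unit of time contains one collision of $A$ and $B$ and at most one hit. Hence the sequence of the next $n$ colliding pairs determines $\mathcal M\cap[1,\lfloor n/2\rfloor]$. This set can be chosen in at least $2^{(n-1)/4}$ ways.

The sequence of the next $n$ colliding pairs is locally constant on $\mathcal R_n$. So, for $\eps$ small, we have found points in at least $2^{(n-1)/4}$ different components. For each $\mathcal M$ the component can be taken independent of $\eps$ along a sequence $\eps\to0$, unless infinitely many components occur. In that case we argue as follows. The bounded set $\mathcal R_n$ is semi-algebraic near $z_*$ along the finite orbit segments considered, so only finitely many components are involved. Thus each of the components found has $z_*$ in its closure.
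\end{proof}

For the second theorem, let $\varrho_d$ be the number of balls per unit volume in the densest packing of $\mathbb R^d$ by balls of unit diameter.

\begin{theorem}\label{th:two}
Let $d\ge3$, let all masses equal one, and let $0<\varrho<\varrho_d$. There are $c>0$ and $N_0$, depending only on $d$ and $\varrho$, with the following property. If $N_0\le N\le\varrho L^d$, there is a phase point $z_*$ such that
\begin{equation}\label{eq:lower}
h\ge h(z_*)\ge\exp(cN)\,\frac{\sqrt E}L .
\end{equation}
If moreover $L\ge10N$, then $h\le\exp(C_dN\log N)\sqrt E/L$, with $C_d$ depending only on $d$.
\end{theorem}

\begin{proof}
Choose $\theta\in(0,\frac14]$ so small that, for large $L$, one can place $\varrho L^d$ points at mutual distances greater than one in the part of the torus where the second coordinate lies in $[\theta L+17,L-2]$. By Lemma~\ref{lem:comb} there is a comb with $q\ge c_1N$ teeth and $5q+6\le N$, where $c_1=c_1(d,\varrho)>0$. We use its vertices together with $A$, $B$ and $C'$. The remaining balls are kept at rest at the points just chosen.

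Let $t_0=\tau/4$. Let $z_*$ be the state in which $A$ and $B$ are as in the reference orbit at time $t_0$, and all other balls are at rest. Fix $J$ and a pattern, and hence the functions $f_\alpha$ on $I=[t_0,t_0+J+1]$. None of them has a corner at an endpoint of $I$. We shall construct regular motions on $I$, with initial states tending to $z_*$, in which the collisions on each edge $\alpha$ correspond to the zeros of $f_\alpha$. Constants in error terms may depend on everything fixed so far, but not on the small parameter $\eps$.

\smallskip
\emph{Step 1. The pseudo-trajectory.}
For $A,B,C,C'$ we use the two solutions of Section~\ref{sec:source}. The data and impulses of the copy along $e_2$ are multiplied by $\eps^3$, and those of the copy along $e_3$ by $\eps^2$. Each copy carries the unknowns listed in \eqref{eq:nondeg}.

Next we tilt the edges of the comb. The first edge keeps the direction $e_3$. For adjacent edges $\alpha,\alpha'$ with $k(\alpha')<k(\alpha)$, we require that the unit vectors along them, pointing away from the common vertex, have scalar product
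\begin{equation}\label{eq:tilt}
-2\,\eps^{k(\alpha)-k(\alpha')} .
\end{equation}
The exponent is $1$ or $2$. The comb is a tree, and at each vertex there are at most three edges, originally orthogonal. So the new directions can be chosen successively from the root, and they tend to the original ones as $\eps\to0$.

Starting from $C$, we give the far end of each edge $\alpha$ a position and a velocity along the tilted direction of $\alpha$, in such a way that
\[
g_\alpha(t_0)=\eps^{k(\alpha)}f_\alpha(t_0),\qquad\dot g_\alpha(t_0)=\eps^{k(\alpha)}\dot f_\alpha(t_0).
\]
This velocity is $O(\eps^{k(\alpha)})$. For the first edge this holds because the initial velocity of $C$ is orthogonal to $e_3$, and for the others it follows from \eqref{eq:tilt} by induction. The last ball receives in addition a velocity orthogonal to its edge, of squared length $2(1-\eta)\tau^{-1}\eps^{k(\alpha_*)}$.

Finally, for each zero in $I$ of each $f_\alpha$ we put an event $\beta$ on the edge $\alpha$, with time $t_\beta$ and impulse $\eps^{k(\alpha)}\ell_\beta$. The numbers $t_\beta,\ell_\beta$ are unknowns. Their nominal values are the zero in question and the slope of $f_\alpha$ just after it. This slope is positive, and it equals $1$ if $\alpha\ne\alpha_*$.

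Let $p$ be the vector of all unknowns and $\bar p$ its nominal value. Events which share a ball have different nominal times. Therefore, for $p$ in a fixed small neighbourhood of $\bar p$, their order is fixed and the pseudo-trajectory depends continuously on $p$. The estimates below are uniform in this neighbourhood.

\smallskip
\emph{Step 2. The limit $\eps\to0$.}
The comb acts on $A,B,C,C'$ only through finitely many impulses $O(\eps^5)$ on $C$, at times away from the passes. All other perturbations of these four balls are $O(\eps^2)$. Their motion is therefore given by the linearization, up to errors $O(\eps^4)$. In particular
\begin{equation}\label{eq:driver}
\eps^{-3}g_{AC}(t_j)=\gamma_j+O(\eps),\qquad\eps^{-2}g_{BC'}(t_j')=\gamma_j'+O(\eps^2),
\end{equation}
where $\gamma_j'$ is the linearized gap of the second copy. Also $t_j=j+\frac12+O(\eps^2)$, and
\begin{equation}\label{eq:incl}
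e_3\cdot(x_A-x_C)(t_j)=\eps^2\zeta_j+O(\eps^3).
\end{equation}
Here $\gamma_j$, $\gamma_j'$ and $\zeta_j$ are affine functions of $p$.

The velocity of $C$ is $O(\eps^3)$. The far end of an edge $\alpha$ receives impulses only from $\alpha$ and from edges of higher level. Its velocity thus remains $O(\eps^{k(\alpha)})$, apart from the extra velocity of the last ball. That one is $O(\eps^3)$, since $k(\alpha_*)\ge6$. Hence all edge vectors stay within $O(\eps^3)$ of their initial values, and the scalar products \eqref{eq:tilt} are preserved up to $O(\eps^3)$.

Consider an edge $\alpha$ of level $k$. We list the contributions to $\ddot g_\alpha$ given by \eqref{eq:free} and \eqref{eq:jumps}.
\begin{itemize}
\item For $\alpha\ne\alpha_*$, the squared relative velocity is $O(\eps^{2k-4})$, which is $o(\eps^k)$ because $k\ge5$. For $\alpha_*$ it is $\eps^k\big(2(1-\eta)/\tau+o(1)\big)$.
\item An event $\beta$ on $\alpha$ changes $\dot g_\alpha$ by $\eps^k(2\ell_\beta+o(1))$.
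\item An event $\beta$ on an input of $\alpha$ changes it by $\eps^k(-2\ell_\beta+o(1))$, by \eqref{eq:tilt}.
\item An event on an adjacent edge of higher level changes it by $o(\eps^k)$.
\item For the first edge, the $j$-th pass changes it by $\eps^5(\lambda_j\zeta_j+O(\eps))$. This follows from \eqref{eq:incl}, since the edge vector is $e_3+O(\eps^3)$ and the impulse is $\eps^3\lambda_j$.
\end{itemize}
Consequently $\eps^{-k}g_\alpha$ converges uniformly to the function $f_\alpha^p$ which has the same initial data as $f_\alpha$ and satisfies
\begin{equation}\label{eq:limit}
\ddot f^p_\alpha=\chi_\alpha+2\sum_{\beta\text{ on }\alpha}\ell_\beta\,\delta_{t_\beta}-2\sum_{\beta\text{ on an input of }\alpha}\ell_\beta\,\delta_{t_\beta}.
\end{equation}
Here $\chi_{\alpha_*}=2(1-\eta)/\tau$, and $\chi_\alpha=0$ for the other edges. For the first edge, the last term is replaced by $\sum_j\lambda_j\zeta_j\delta_{j+1/2}$. The one-sided derivatives also converge uniformly near the events of $\alpha$. By \eqref{eq:const}, \eqref{eq:saw} and \eqref{eq:last}, we have $f_\alpha^{\bar p}=f_\alpha$.

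\smallskip
\emph{Step 3. Solving the collision equations.}
Let $F_\eps(p)$ consist of the left-hand sides of \eqref{eq:driver} and, for each event $\beta$ on an edge $\alpha$, of the two numbers
\[
\eps^{-k(\alpha)}g_\alpha(t_\beta),\qquad\eps^{-k(\alpha)}\dot g_\alpha(t_\beta-)+\ell_\beta .
\]
There are as many components as unknowns. By Step 2, $F_\eps$ converges uniformly to the map $F_0$ with components
\[
\gamma_j,\qquad\gamma_j',\qquad f^p_\alpha(t_\beta),\qquad\dot f^p_\alpha(t_\beta-)+\ell_\beta .
\]
This map is smooth near $\bar p$, and $F_0(\bar p)=0$.

List first the unknowns of the two copies of \eqref{eq:lin}, and then the pairs $(t_\beta,\ell_\beta)$ in order of nominal time. In this order $DF_0(\bar p)$ is block triangular. The first two diagonal blocks are invertible by \eqref{eq:nondeg}. The block of an event $\beta$ is
\[
\begin{pmatrix}\dot f_\alpha(t_\beta-)&0\\ \chi_\alpha&1\end{pmatrix},
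\]
which is invertible because $\dot f_\alpha(t_\beta-)<0$. Lemma~\ref{lem:brouwer} gives zeros $p_\eps\to\bar p$. For small $\eps$ all impulses are positive, so by \eqref{eq:true} all events are elastic collisions.

There are no other contacts. For the pairs $\{A,C\}$ and $\{B,C'\}$ this is Remark~\ref{rem:adm}. On an edge $\alpha$, the gap vanishes at each of its events. In a fixed neighbourhood of such an event it decreases strictly before and increases strictly after, by the convergence of the derivatives. Elsewhere it is positive, by uniform convergence to $f_\alpha$. The pair $\{A,B\}$ collides elastically by construction, and all remaining pairs stay at distance greater than one in the limit $\eps\to0$. We have therefore obtained regular motions whose initial states tend to $z_*$.

\smallskip
\emph{Step 4. Counting.}
The list of the ball $P_{r-1}$ contains one collision with $P_{r-2}$ for each point of $S_{\alpha_*}$. Between two consecutive ones there is either one collision with $P_r$ or none, according to the pattern. So the history determines the pattern in the corresponding range of times.

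Given $T$, take $J>T$ and restrict the motions to an interval of length $T$. A small perturbation removes a possible collision at its end. Each time interval of length $2\tau$ offers one binary choice, so that
\[
\log_2\mathcal N(T,z_*)\ge\frac{T-2}{2\tau}-1 .
\]
The energy of $z_*$ is $(L-2)^2/4$. By Remark~\ref{rem:norm}, at energy $E$ we get
\[
h(z_*)\ge2^q\log2\,\frac{\sqrt E}{L-2}.
\]
Since $q\ge c_1N$, this proves \eqref{eq:lower}.

\smallskip
\emph{Step 5. The upper bound.}
Let $M_N$ be the largest number of collisions of at most $N$ identical balls in $\mathbb R^d$. Burdzy \cite{Burdzy} proved that $\log M_N\le c_dN\log N$.

Let $L\ge10N$, and consider a time interval of length $L/(10N\sqrt E)$. All speeds are at most $\sqrt{2E}$. Hence two balls which collide during this interval start at distance at most $0.4L/N$. Join such pairs by their shortest segments. Every simple cycle of the resulting graph has length less than $L$, so each connected component lifts to $\mathbb R^d$. On the given interval, the lifted balls perform a hard ball motion in free space. The interval thus contains at most $NM_N$ collisions.

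A regular motion on $[0,T]$ has therefore at most $m=NM_N(10N\sqrt E\,T/L+1)$ collisions, and $\mathcal N(T)\le N^{2m+2}$. This gives $h\le20N^2M_N\log N\,\sqrt E/L$, and the proof is complete.
\end{proof}

\begin{remark}
At fixed density and fixed energy per ball, $\sqrt E/L$ is of order $N^{1/2-1/d}$. Thus $h$ grows at least exponentially in the thermodynamic limit.
\end{remark}

\subsection{Histories vs.\ entropy}

For planar Sinai billiards with finite horizon, the growth rate of the number of smooth branches serves as the definition of topological entropy \cite{BD}. The linear bound on $K_n$ is a basic ingredient of that theory: it ensures that the branches which meet at a single point make no contribution to the rate.

For hard balls the situation is different. By Theorem~\ref{th:two}, a single phase point contributes a rate exponential in $N$. The entropy of the Liouville measure, by contrast, is of order $N$ at low density \cite{Chernov}. In particular, no bound of the form $\mathcal N(T)\le C_N\exp(P(N)T)$, with $P$ a polynomial, can hold at fixed density and temperature.

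We stress that $\eps$ is chosen after $T$ in both proofs. Our motions stay in a neighbourhood of the reference orbit which shrinks as $T$ grows, and they are not separated at any fixed resolution. We therefore claim no lower bound on Bowen's entropy or on the entropy of an invariant measure. Nor do the theorems exclude good mixing properties. They show that a proof of such properties cannot rely on \eqref{eq:hyp}.

\subsection{Conclusions}

The complexity hypothesis fails for three or more hard balls, and no choice of masses or of small radii restores it. One ball at rest beside a periodic orbit of two others is enough. With many identical balls in dimension at least three, the same orbit drives a frequency doubling mechanism for an arbitrarily long time, and the growth rate of the number of histories becomes exponential in $N$.

The original conjecture on dispersing tables \cite{BGST} is not affected by these results. Three questions on hard balls remain open here: whether Theorem~\ref{th:two} holds in the plane, whether the factor $\log N$ in its upper bound is needed, and whether Bowen's entropy also grows exponentially with $N$.

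\begin{thebibliography}{99}

\bibitem{AA} S. Aubry and G. Abramovici, Chaotic trajectories in the standard map. The concept of anti-integrability, \emph{Physica D}, \textbf{43} (1990), 199--219.

\bibitem{BD} V. Baladi and M. F. Demers, On the measure of maximal entropy for finite horizon Sinai billiard maps, \emph{J. Amer. Math. Soc.}, \textbf{33} (2020), 381--449.

\bibitem{BGST} P. B\'alint, T. Gilbert, D. Sz\'asz and I. P. T\'oth, What mathematical billiards teach us about statistical physics?, arXiv:2009.06284.

\bibitem{BT08} P. B\'alint and I. P. T\'oth, Exponential decay of correlations in multi-dimensional dispersing billiards, \emph{Ann. Henri Poincar\'e}, \textbf{9} (2008), 1309--1369.

\bibitem{BT12} P. B\'alint and I. P. T\'oth, Example for exponential growth of complexity in a finite horizon multi-dimensional dispersing billiard, \emph{Nonlinearity}, \textbf{25} (2012), 1275--1297.

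\bibitem{BFK1} D. Burago, S. Ferleger and A. Kononenko, Uniform estimates on the number of collisions in semi-dispersing billiards, \emph{Ann. of Math.}, \textbf{147} (1998), 695--708.

\bibitem{BFK2} D. Burago, S. Ferleger and A. Kononenko, Topological entropy of semi-dispersing billiards, \emph{Ergodic Theory Dynam. Systems}, \textbf{18} (1998), 791--805.

\bibitem{BI} D. Burago and S. Ivanov, Examples of exponentially many collisions in a hard ball system, \emph{Ergodic Theory Dynam. Systems}, \textbf{41} (2021), 2754--2769.

\bibitem{Burdzy} K. Burdzy, An improved upper bound on the number of billiard ball collisions, \emph{Comm. Math. Phys.}, \textbf{391} (2022), 107--141.

\bibitem{Chernov} N. Chernov, Entropy values and entropy bounds, in \emph{Hard Ball Systems and the Lorentz Gas}, Encyclopaedia Math. Sci. \textbf{101}, Springer, Berlin, 2000.

\bibitem{CM} N. Chernov and R. Markarian, \emph{Chaotic Billiards}, Amer. Math. Soc., Providence, 2006.

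\bibitem{DL} M. F. Demers and C. Liverani, Recent progress in the application of transfer operators to dispersing billiards, arXiv:2606.10155.

\bibitem{Nordmark} A. B. Nordmark, Non-periodic motion caused by grazing incidence in an impact oscillator, \emph{J. Sound Vibration}, \textbf{145} (1991), 279--297.

\bibitem{PST} M. Pulvirenti, S. Simonella and A. Trushechkin, Microscopic solutions of the Boltzmann--Enskog equation in the series representation, arXiv:1802.05926.

\bibitem{Qiu} H. Qiu, Example of exponentially many collisions of identical hard disks in the plane, arXiv:2610.14282.

\bibitem{Simanyi} N. Sim\'anyi, Singularities and non-hyperbolic manifolds do not coincide, \emph{Nonlinearity}, \textbf{26} (2013), 1703--1717.

\bibitem{Szasz} D. Sz\'asz, Multidimensional hyperbolic billiards, arXiv:1701.02955.

\bibitem{Young} L.-S. Young, Statistical properties of dynamical systems with some hyperbolicity, \emph{Ann. of Math.}, \textbf{147} (1998), 585--650.

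\end{thebibliography}

\end{document}
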